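\documentclass{amsart}
\usepackage{enumerate,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand\Ac{{\mathcal A}}
\newcommand\Bc{{\mathcal B}}
\newcommand\Hc{{\mathcal H}}
\newcommand\Kc{{\mathcal K}}
\newcommand\Lc{{\mathcal L}}
\newcommand\Mc{{\mathcal M}}
\newcommand\Nc{{\mathcal N}}
\newcommand\Pc{{\mathcal P}}
\newcommand\Qc{{\mathcal Q}}
\newcommand\Rc{{\mathcal R}}
\newcommand\Sc{{\mathcal S}}
\newcommand\Xc{{\mathcal X}}
\newcommand\Cpx{{\mathbb C}}
\newcommand\Db{{\mathbb D}}
\newcommand\Eb{{\mathbb E}}
\newcommand\Fb{{\mathbb F}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Lat}{Lat}
\DeclareMathOperator{\dist}{dist}

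\begin{document}

\title[Bicommutants and hyperinvariant subspaces]{Bicommutants and hyperinvariant subspaces of operators affiliated to tracial von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a bicommutant theorem for arbitrary sets of operators affiliated to a tracial von Neumann algebra $\Mc$, with no self-adjointness assumption.
For a log-integrable operator $T$, the bicommutant consists exactly of the operators affiliated to $\Mc$ that are limits in measure of polynomials in $T$ and two Haar unitaries free from $\Mc$.
This yields a converse to the Haagerup--Schultz theorem: the hyperinvariant projections of $T$ are exactly the projections of $\Mc$ that are strong limits of Haagerup--Schultz projections of free perturbations of such polynomials.
The free unitaries are not needed for transitive algebras containing a masa or an irreducible subfactor.
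As a consequence, every strongly closed lattice of projections in a II$_1$-factor that contains the projections of an irreducible subfactor is reflexive.
We also answer a question of Dykema, Sukochev and Zanin by showing that a hyperinvariant subspace of an unbounded operator need not be invariant.
\end{abstract}


\maketitle

\section{Introduction}

Let $\Mc$ be a von Neumann algebra with a normal, faithful, tracial state $\tau$, acting on $\Hc=L^2(\Mc,\tau)$.
Let $\Sc(\Mc)$ be the algebra of operators affiliated to $\Mc$, with the topology of convergence in measure.
Haagerup and Schultz~\cite{HS2} attached to every $T\in\Mc$ a family of hyperinvariant projections that split the Brown measure of $T$.
They did this by adding a small free perturbation to $T$, integrating the resolvent along a circle, and passing to a limit.
Dykema, Sukochev and Zanin~\cite{DSZ} extended the construction, with projections in a larger algebra, to
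$$\Lc_{\log}(\Mc)=\{T\in\Sc(\Mc)\mid\tau(\log(1+|T|))<\infty\}.$$
In Appendix~A of that paper they raised the problem of understanding hyperinvariant subspaces of unbounded operators.

The Brown measure does not account for all hyperinvariant subspaces, even of a bounded operator.
The quasinilpotent DT-operator has a continuum of them~\cite{DH}; see also~\cite{Dy}.
On the other hand, it was recently shown that there are nonzero quasinilpotent operators with no nontrivial invariant projection in the hyperfinite II$_1$-factor~\cite{OA}, and indeed in every II$_1$-factor with separable predual~\cite{Ch}.
What remains is to say which subspaces are hyperinvariant.
We show that the method of Haagerup and Schultz finds all of them, provided that it is applied to polynomials in $T$ and free variables.

As in~\cite{DSZ}, we say that $S\in B(\Hc)$ {\em permutes} with $T\in\Sc(\Mc)$ if $ST\subseteq TS$.
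For $\Xc\subseteq\Sc(\Mc)$, put
\begin{align*}
\Xc'&=\{S\in B(\Hc)\mid S\text{ permutes with every element of }\Xc\},\\
\Xc''&=\{T\in\Sc(\Mc)\mid\text{every element of }\Xc'\text{ permutes with }T\}.
\end{align*}
A closed subspace is {\em hyperinvariant} for $\Xc$ if it is invariant under $\Xc'$.
Its projection lies in $\Mc$, because $\Mc'\subseteq\Xc'$.

Throughout, $\Mc_1=\Mc*L(\Fb_2)$, and $u,v$ are the canonical generators of $L(\Fb_2)$.
We let $\Pc(\Xc)\subseteq\Sc(\Mc_1)$ be the algebra of noncommutative polynomials in $u$, $v$ and the elements of $\Xc$.
No adjoints occur in these polynomials.
We let $\Rc(\Xc)$ be the smallest subalgebra of $\Sc(\Mc_1)$ that contains $\Pc(\Xc)$ and is closed under inverses and under limits in measure.
Our first theorem identifies the bicommutant.

\begin{thm}\label{thm:bicomm}
For every $\Xc\subseteq\Sc(\Mc)$, we have $\Xc''=\Sc(\Mc)\cap\Rc(\Xc)$.
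If $\Xc\subseteq\Lc_{\log}(\Mc)$, then an operator $T\in\Sc(\Mc)$ belongs to $\Xc''$ if and only if it is a limit in measure of elements of $\Pc(\Xc)$.
\end{thm}

For self-adjoint $\Xc$, the bicommutant is described by von Neumann's theorem; see~\cite{Liu} for affiliated operators.
For non-self-adjoint operator algebras, Blecher and Solel~\cite{BS} obtained a double commutant theorem by choosing suitable representations of the algebra.
In Theorem~\ref{thm:bicomm}, the representation is given and $\Xc$ is arbitrary.
The free unitaries cannot be omitted, as one sees from the upper triangular $2\times2$ matrices or, for a single operator, from Appendix~\ref{app:hyp}.
If $\Xc$ consists of bounded operators, one unitary is enough (Corollary~\ref{cor:one}).

Our second theorem describes all hyperinvariant subspaces.
Let $Z=xy^{-1}$, where $x,y$ are $*$-free circular elements that are $*$-free from $\Mc_1$.
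For $A\in\Lc_{\log}(\Mc_1)$ and $\eps>0$, let $P(A+\eps Z,\Db)$ be the Haagerup--Schultz projection of $A+\eps Z$ for the unit disk (see~\S\ref{subsec:HS}).

\begin{thm}\label{thm:hyp}
Let $\Xc\subseteq\Lc_{\log}(\Mc)$ and let $p\in\Mc$ be a projection.
The following are equivalent.
\begin{enumerate}[{\rm (a)}]
\item $p\Hc$ is hyperinvariant for $\Xc$.
\item There are $A_n\in\Pc(\Xc)$ such that $p\Hc$ is the set of all $\xi\in\Hc$ for which there exist $\xi_n\in\operatorname{dom}(A_n)\subseteq L^2(\Mc_1)$ with $\|\xi_n-\xi\|\to0$ and $\|A_n\xi_n\|\to0$.
\item There are $A_n\in\Pc(\Xc)$ such that $P(A_n+\frac1nZ,\Db)\to p$ strongly.
\end{enumerate}
For arbitrary $\Xc\subseteq\Sc(\Mc)$, conditions {\rm (a)} and {\rm (b)} are equivalent if $\Pc(\Xc)$ is replaced by $\Rc(\Xc)$.
\end{thm}

The projections of~\cite{HS2} for disks arise from~(c) with $A_n=(T-\lambda)/r$.
Likewise, the subspaces $E(T,r)$ of~\cite{HS2} and~\cite{DSZ} are built from subspaces of the form~(b) with $A_n=(T/s)^n$.
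We obtain a criterion that applies whether or not the Brown measure is a point mass.

\begin{cor}\label{cor:crit}
A set $\Xc\subseteq\Lc_{\log}(\Mc)$ has a nontrivial hyperinvariant subspace if and only if there are a nonzero projection $p\in\Mc$ and $A_n\in\Pc(\Xc)$ such that $A_np$ tends to $0$ in measure, while $A_n$ does not.
\end{cor}

Many transitive algebras contain approximately free elements of their own.
For these, Theorem~\ref{thm:bicomm} becomes a density theorem in the style of Burnside and Jacobson, in which no larger algebra appears.

\begin{thm}\label{thm:density}
Let $\Mc$ be a II$_1$-factor.
Let $\Bc$ be the closure in measure of a unital subalgebra of $\Lc_{\log}(\Mc)$ or, more generally, a unital subalgebra of $\Sc(\Mc)$ that is closed in measure and under inverses.
Suppose that one of the following holds.
\begin{enumerate}[{\rm (a)}]
\item $\Bc$ contains a maximal abelian $*$-subalgebra of $\Mc$, and $0$ and $1$ are the only projections of $\Mc$ that are invariant under $\Bc\cap\Mc$.
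\item $\Bc$ contains a subfactor $\Nc\subseteq\Mc$ that is irreducible, that is, $\Nc'\cap\Mc=\Cpx$.
\item $\Bc$ contains $a_1,\ldots,a_d$ with $\sum a_i^*a_i=\sum a_ia_i^*=1$, whose only common invariant projections in $\Mc$ are $0$ and $1$.
\end{enumerate}
Then $\Bc=\Bc''$.
In particular, $\Bc=\Sc(\Mc)$ if and only if $\Bc'=\Mc'$.
\end{thm}

Hypothesis~(a) is the one in Arveson's density theorem~\cite{Ar67}, with $\Mc$ in place of $B(\Hc)$.
It does not force $\Bc=\Sc(\Mc)$; see Appendix~\ref{app:fock}.
Affiliated operators were used to study transitive algebras containing $\Mc'$ by Fang, Hadwin and Ravichandran~\cite{FHR}.

Our last theorem concerns reflexivity.
For a set $\Lambda$ of projections in $\Mc$, let $\Alg\Lambda$ be the algebra of all $S\in B(\Hc)$ that leave their ranges invariant, and let $\Lat\Alg\Lambda$ be its lattice of invariant projections.
One calls $\Lambda$ {\em reflexive} if $\Lambda=\Lat\Alg\Lambda$.

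\begin{thm}\label{thm:lattice}
\begin{enumerate}[{\rm (a)}]
\item In a II$_1$-factor, every strongly closed lattice of projections that contains all the projections of an irreducible subfactor is reflexive.
\item For every tracial $\Mc$ and every set $\Lambda$ of projections in $\Mc$, we have $\Lat\Alg\Lambda=\Mc\cap\Lambda_1$, where $\Lambda_1$ is the smallest strongly closed lattice in $\Mc_1$ containing $\Lambda$ and the projections of $L(\Fb_2)$.
\end{enumerate}
\end{thm}

Part~(a) may be compared with Arveson's theorem~\cite{Ar74} on commutative lattices.
In finite von Neumann algebras, $\Lat\Alg\Lambda$ was computed for three free projections by Ge and Yuan~\cite{GY}, and for double triangles by Hou and Yuan~\cite{HY}.

\medskip
The paper is organized as follows.
Section~\ref{sec:prelims} collects background material and Section~\ref{sec:strategy} outlines the arguments.
Theorem~\ref{thm:bicomm} is proved in Sections~\ref{sec:inverses} and~\ref{sec:bicomm}.
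Theorems~\ref{thm:hyp}, \ref{thm:density} and~\ref{thm:lattice} are proved in Sections~\ref{sec:hyp}, \ref{sec:density} and~\ref{sec:lattice}.
Appendix~\ref{app:hyp} answers Question~A.6 of~\cite{DSZ}, and Appendix~\ref{app:fock} gives a transitive algebra that is not dense in measure, together with a question that we leave open.

\section{Preliminaries}\label{sec:prelims}

All inclusions of tracial von Neumann algebras are unital and preserve the trace.

\subsection{Affiliated operators}

We refer to~\cite{FK} for the singular value function $\mu(t,T)$ and for H\"older's inequality in $L^t(\Mc)$, $0<t\le\infty$.
The normalized trace on $M_n(\Mc)$ is denoted $\tau_n$.
For a column $e\in\Mc^n$, we put $\|e\|_2^2=\tau(e^*e)$.
The rank $\rk(T)$ is the trace of the support of $|T|$.
It is lower semicontinuous under weak convergence of the distribution of $|T|$.

The algebra $\Sc(\Mc)$ is complete and metrizable.
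An element of it is invertible if and only if it is injective, and inversion is continuous on the invertible elements.
The operator $T-\lambda$ is invertible for all but countably many $\lambda\in\Cpx$, since the traces of the eigenprojections of $T$ add up to at most $1$.
The projection onto the graph of $T$ is
$$\Gamma(T)=\begin{pmatrix}1\\T\end{pmatrix}(1+T^*T)^{-1}\begin{pmatrix}1&T^*\end{pmatrix}\in M_2(\Mc),$$
and the range projection of an idempotent $E$ is $E(E+E^*-1)^{-1}$.
Both maps are therefore continuous from the measure topology to the strong topology.

\begin{defi}
A {\em closed rational subalgebra} of $\Sc(\Mc)$ is a unital subalgebra that is closed in measure and contains the inverse of each of its injective elements.
\end{defi}

\begin{lem}\label{lem:matrix}
If $\Bc$ is a closed rational subalgebra of $\Sc(\Mc)$, then $M_n(\Bc)$ is a closed rational subalgebra of $\Sc(M_n(\Mc))$.
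\end{lem}
\begin{proof}
Let $A\in M_n(\Bc)$ be injective.
For $\lambda$ outside a countable set, all upper left square corners of $A-\lambda$ are invertible.
Induction with Schur complements gives $(A-\lambda)^{-1}\in M_n(\Bc)$.
Now let $\lambda\to0$.
\end{proof}

\subsection{Permuting operators}

Suppose that $\Mc$ acts normally on a Hilbert space $\Kc$.
We say that $S\in B(\Kc)$ {\em preserves} a projection $\pi\in M_n(\Mc)$ if $(1-\pi)(S\otimes1_n)\pi=0$.
This condition passes to strong limits of projections.
Moreover, $S$ permutes with $T$ if and only if it preserves $\Gamma(T)$.
Projections $p,q$ are {\em complementary} if $p\wedge q=0$ and $p\vee q=1$.

\begin{lem}\label{lem:permute}
Let $S\in B(\Kc)$.
\begin{enumerate}[{\rm (a)}]
\item The elements of $\Sc(\Mc)$ with which $S$ permutes form a closed rational subalgebra, and $S$ preserves their kernel and range projections.
\item If $p,q\in\Mc$ are complementary, then $E=p(p+q)^{-1}$ is the idempotent with range $p$ and kernel $q$.
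If $S$ preserves $p$ and $q$, then it permutes with $E$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The natural domain of a sum or a product is a core, and the commutation relation is immediate on it.
The graph of an inverse is the flipped graph.
Closedness follows from the continuity of $\Gamma$.
The last assertion is clear.

(b) The range of $(1-E)p=q(p+q)^{-1}p$ lies under $p\wedge q$, so $Ep=p$.
Similarly, $Eq=0$.
Thus $E(\xi+\eta)=\xi$ for $\xi\in p\Kc$ and $\eta\in q\Kc$.
The space $p\Kc+q\Kc$ contains the domain of $(p+q)^{-1}$, so it is a core for $E$.
\end{proof}

The next lemma allows us to change the algebra.
For hyperinvariant subspaces of a bounded operator, part~(a) is in~\cite{Dy}.

\begin{lem}\label{lem:change}
Let $\Mc\subseteq\Nc$ be tracial von Neumann algebras.
\begin{enumerate}[{\rm (a)}]
\item Let $\Pi\cup\{\pi_0\}$ be a set of projections in $\bigcup_nM_n(\Mc)$.
If every bounded operator on $\Hc$ that preserves all of $\Pi$ preserves $\pi_0$, then the same holds on $L^2(\Nc)$.
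\item If $\Nc=\Mc*\Qc$, then every $S\in B(\Hc)$ extends to an operator $\widetilde S\in B(L^2(\Nc))$ that commutes with $\Qc$ and preserves exactly the same projections in $\bigcup_nM_n(\Mc)$ as $S$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Decomposing $L^2(\Nc)$ into cyclic $\Mc$-modules, we find $\Mc$-linear partial isometries $V_i:\Hc\to L^2(\Nc)$ with $\sum V_iV_i^*=1$.
An operator $S$ on $L^2(\Nc)$ preserves $\pi$ if and only if every $V_i^*SV_j$ does.

(b) We have $L^2(\Nc)=(\Cpx\oplus\mathcal F)\otimes\Hc$, where $\mathcal F$ is spanned by the reduced words whose last letter comes from $\Qc$.
The algebra $\Qc$ acts on the first tensor factor only.
The algebra $\Mc$ acts in the standard way on $\Cpx\otimes\Hc$, and it acts on the first factor only of $\mathcal F\otimes\Hc$.
Take $\widetilde S=1\otimes S$.
\end{proof}

\subsection{Circular matrices}

Our reference for free probability is~\cite{VDN}.
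A rectangular matrix is {\em circular over} $\Mc$ if its entries are $*$-free circular elements of variance $1$ and are $*$-free from $\Mc$.
A square matrix of this kind is itself a circular element, so its modulus has a quarter-circular law.
In particular, it is invertible, with inverse in $L^t$ for all $t<1$.
The following invariance is well known; compare Proposition~4.4 of~\cite{HS2}.

\begin{lem}\label{lem:circ}
If $Y$ is an $s\times r$ matrix that is circular over $\Mc$, then so is $\alpha Y\beta$, for all unitaries $\alpha\in M_s(\Mc)$ and $\beta\in M_r(\Mc)$.
\end{lem}
\begin{proof}
By~\cite{NSS}, $Y$ is circular over $\Mc$ if and only if the only nonzero $\Mc$-valued free cumulants of its entries and their adjoints are
$$\kappa(Y_{ij}x,Y_{kl}^*)=\kappa(Y_{ij}^*x,Y_{kl})=\delta_{ik}\delta_{jl}\tau(x),\qquad(x\in\Mc).$$
For $\alpha Y\beta$, the first of these equals $\sum_{a,b}\alpha_{ia}\tau(\beta_{bj}x\beta_{bl}^*)\alpha_{ka}^*=\delta_{ik}\delta_{jl}\tau(x)$, and the second is computed in the same way.
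The other cumulants vanish by multilinearity.
\end{proof}

\subsection{Brown measure and Haagerup--Schultz projections}\label{subsec:HS}

The Fuglede--Kadison determinant is multiplicative on the algebra $\Lc_{\log}(\Mc)$; see~\cite{HS1}.
By factoring, it follows that the Brown measure $\nu_A$ satisfies
\begin{equation}\label{eq:brown}
\tau(\log|h(A)|)=\int\log|h|\,d\nu_A
\end{equation}
for every polynomial $h$.
The Brown measure of a block triangular operator is the weighted mean of the Brown measures of its diagonal blocks~\cite[Proposition~2.24]{HS1}.
In particular, an idempotent $E\in\Lc_{\log}(\Mc)$ has Brown measure $\rk(E)\delta_1+(1-\rk(E))\delta_0$.

A {\em Haagerup--Schultz projection} for $A$ and a Borel set $K$ is a projection $p$ with $Ap=pAp$ and $\tau(p)=\nu_A(K)$, such that the Brown measure of $Ap$, computed in the corner, is concentrated on $K$.
We use the following known results.

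\begin{thm}\label{thm:known}
Let $A\in\Lc_{\log}(\Mc)$.
Let $Z=xy^{-1}$, where $x,y$ are $*$-free circular elements that are $*$-free from $\Mc$.
\begin{enumerate}[{\rm (a)}]
\item {\rm(\cite[Theorem~1.1]{DSZ})} For every Borel set $K$, some tracial von Neumann algebra containing $\Mc$ contains a Haagerup--Schultz projection for $A$ and $K$.
\item {\rm(\cite[Theorems~5.1 and~6.6]{HS2}, \cite[\S\S2.5--2.6]{DSZ})} Let $\eps>0$ and $\frac12<t<\frac23$.
The map $z\mapsto(z-A-\eps Z)^{-1}$ is Lipschitz from $\Cpx$ to $L^t$, with a constant that depends only on $\eps$ and $t$.
The Riemann integral
$$E(A+\eps Z)=\frac1{2\pi i}\int_{\partial\Db}(z-A-\eps Z)^{-1}\,dz$$
converges in $L^t$ to an idempotent.
Its range projection $P(A+\eps Z,\Db)$ is a Haagerup--Schultz projection for $A+\eps Z$ and $\Db$.
\item {\rm(\cite[Lemma~6.4]{DSZ})} Suppose that $\nu_A(\partial\Db)=0$ and $0<\nu_A(\Db)<1$.
For every free ultrafilter, the sequence $P(A+\frac1nZ,\Db)$ represents, in the ultrapower, a Haagerup--Schultz projection for $A$ and $\Db$.
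\end{enumerate}
\end{thm}

\section{Strategy of the proofs}\label{sec:strategy}

When $\Mc$ is diffuse, the space $\Sc(\Mc)$ has no nonzero continuous linear functionals.
So approximation in measure cannot be proved by duality in the usual way.
We proceed as follows.
\begin{enumerate}[{\rm (a)}]
\item We apply the Hahn--Banach theorem in the trace class of $\Hc$.
For $T\in\Xc''$, this produces a linear system with coefficients in the span of $1$ and $\Xc$.
The system describes the graph of $T$ up to two error columns $e$ and $f$.
These are small in $L^2$, but their length is not controlled.
\item We impose additional equations, with coefficient matrix $Y$, to make the system square.
Its solution is a rational expression in $\Xc$ and $Y$.
Up to fixed factors, it differs from $T$ by $f^*U(YU)^{-1}Ye$, where $U$ is an isometry.
\item When $Y$ is circular, this error is at most a constant times $\|e\|_2\|f\|_2$ in $L^{1/3}$.
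The constant does not depend on the size of the system.
\end{enumerate}
These steps occupy Section~\ref{sec:bicomm}.
The inverses are removed in Section~\ref{sec:inverses}, using Runge's theorem and the projections of~\cite{DSZ}.

For Theorem~\ref{thm:hyp}, we apply Theorem~\ref{thm:bicomm} to the idempotent determined by a hyperinvariant projection and a free complement.
For Theorem~\ref{thm:density}, a central limit argument produces an approximately circular matrix $Y$ inside $\Bc$.
Theorem~\ref{thm:lattice} follows by applying Theorem~\ref{thm:density} to the coordinate ring of the lattice.

\section{Inverses as limits of polynomials}\label{sec:inverses}

Let $m$ be normalized Lebesgue measure on the unit circle.
For bounded $B$, the next lemma follows from Theorem~8.1 of~\cite{HS2}.
We use a Szeg\H{o}-type comparison with a circulant matrix.

\begin{lem}\label{lem:powers}
Let $B\in\Lc_{\log}(\Mc)$ satisfy $\int\tau(\log|1-zB|)\,dm(z)=0$.
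Then $2^{-n}B^n\to0$ in measure.
\end{lem}
\begin{proof}
Let $N_n\in M_n(\Cpx)$ be the nilpotent shift and put $D_n=1-B\otimes N_n$.
Then $\tau_n(\log|D_n|)=0$, and $B^{n-1}$ is an entry of $D_n^{-1}$.
Hence, for $0<\eta<1$,
$$\tau(\log(1+\eta^2|B^{n-1}|^2))\le n\,\tau_n(\log(1+\eta^2|D_n^{-1}|^2))=n\,\tau_n(\log(|D_n|^2+\eta^2)).$$
Replacing $N_n$ by the cyclic shift changes $D_n$ by an operator of normalized rank at most $1/n$.
The resulting matrix is unitarily equivalent to $\bigoplus_{z^n=1}(1-zB)$.
So the distribution of $|D_n|$ converges weakly to the $m$-average of the distributions of $|1-zB|$.
Since $\mu(t,D_n)\le1+\mu(t,B)$, dominated convergence gives
$$\lim_{n\to\infty}\tau_n(\log(|D_n|^2+\eta^2))=\int\tau(\log(|1-zB|^2+\eta^2))\,dm(z).$$
The right-hand side decreases to $0$ as $\eta\to0$.
Since $\log(1+t^2)\le\log(1+\eta^2t^2)-2\log\eta$, we get $\tau(\log(1+|B^n|^2))=o(n)$.
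By Chebyshev's inequality, the trace of the spectral projection of $|B^n|$ for $((3/2)^n,\infty)$ tends to $0$.
\end{proof}

\begin{prop}\label{prop:inverse}
The closure in measure of a unital subalgebra $\Ac\subseteq\Lc_{\log}(\Mc)$ is a closed rational subalgebra of $\Sc(\Mc)$.
\end{prop}
\begin{proof}
Let $A\in\Ac$.
Suppose that $A-\lambda$ is invertible and $\nu_A(\{\lambda\})=0$; this excludes only countably many $\lambda$.
Choose a closed ray starting at $\lambda$ that is $\nu_A$-null.
Given $0<\eps<1$, choose a compact set $K$ disjoint from the ray, with $\nu_A(K)>1-\eps$.
By Runge's theorem, there is a polynomial $h$ with $h(\lambda)=1$ and $|h|\le\frac12$ on $K$.

Let $p$ be a Haagerup--Schultz projection for $A$ and $K$, as in Theorem~\ref{thm:known}(a).
Put $B=2h(A)p$.
In the corner determined by $p$, formula~\eqref{eq:brown} gives
$$\int\tau(\log|1-zB|)\,dm(z)=\int\log^+|2h|\,d\nu_{Ap}=0.$$
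By Lemma~\ref{lem:powers}, $h(A)^np\to0$ in measure.
The function $g_n(z)=(1-h(z)^n)/(z-\lambda)$ is a polynomial, and
$$\big((A-\lambda)^{-1}-g_n(A)\big)p=(A-\lambda)^{-1}h(A)^np\to0.$$
Since $\tau(1-p)<\eps$ and $\eps$ was arbitrary, $(A-\lambda)^{-1}$ lies in the closure of $\Ac$.

Finally, suppose that $A_k\in\Ac$ converge in measure to an invertible operator $T$.
Choose $\lambda_k\to0$ admissible for $A_k$ as above.
Then $(A_k-\lambda_k)^{-1}\to T^{-1}$.
\end{proof}

\section{Proof of the bicommutant theorem}\label{sec:bicomm}

\begin{lem}\label{lem:cauchy}
There is a universal constant $C$ with the following property.
Let $r>s\ge1$, let $U\in M_{r\times s}(\Mc)$ satisfy $U^*U=1$, and let $e,f\in\Mc^r$.
If the $s\times r$ matrix $Y$ is circular over $\Mc$, then $YU$ is invertible and
$$\|f^*U(YU)^{-1}Ye\|_{1/3}\le C\,\|e\|_2\,\|f\|_2.$$
\end{lem}
\begin{proof}
We use repeatedly that a partial isometry in a finite von Neumann algebra extends to a unitary.
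By Lemma~\ref{lem:circ}, we may assume that $U$ is the inclusion of the first $s$ coordinates.
Write $Y=(y,y')$, $e=(e_1,e_2)$ and $f=(f_1,f_2)$ accordingly.
Then $YU=y$ is invertible and
$$f^*U(YU)^{-1}Ye=f_1^*e_1+f_1^*y^{-1}y'e_2.$$
The first term has $L^1$-norm at most $\|e\|_2\|f\|_2$.

By polar decomposition, $f_1=\alpha(|f_1|,0,\ldots,0)^t$ and $e_2=\beta(|e_2|,0,\ldots,0)^t$, where $\alpha,\beta$ are unitary matrices over $\Mc$.
After replacing $(y,y')$ by $(y\alpha,y'\beta)$, the second term becomes $|f_1|\,z_1\,|e_2|$.
Here $z_1$ is the first entry of the column $z$ that solves $yz=y_1'$, and $y_1'$ is the first column of $y'$.

Write $y=(y_1,y_2)$, where $y_1$ is the first column.
Let $\Nc$ be the von Neumann algebra generated by $\Mc$ and the entries of $y_2$.
The polar decomposition of the square matrix $(0,y_2)$ gives a unitary $\gamma\in M_s(\Nc)$ such that the first row of $\gamma y_2$ vanishes.
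The matrix $(y_1,y_1')$ is circular over $\Nc$, and hence so is $\gamma(y_1,y_1')$.
Let $(c,c')$ be its first row.
The first row of the equation $\gamma yz=\gamma y_1'$ reads $cz_1=c'$.
Thus $\|z_1\|_{1/2}\le2\|c^{-1}\|_{1/2}$, which is a finite universal constant.
H\"older's inequality completes the proof.
\end{proof}

The following construction is an approximate counterpart of the description of dominions by zigzags, an idea that goes back to Isbell~\cite{Is}.

\begin{prop}\label{prop:system}
Let $\Xc\subseteq\Sc(\Mc)$, $T\in\Xc''$ and $\delta>0$.
Put $a=(1+T^*T)^{-1/2}$ and $b=(1+TT^*)^{-1/2}$.
There are integers $r>s\ge1$, an isometry $U\in M_{r\times s}(\Mc)$ and columns $e,f\in\Mc^r$ with $\|e\|_2\|f\|_2<\delta$, such that the following hold.
\begin{enumerate}[{\rm (a)}]
\item $Y_0U$ is invertible for some $Y_0\in M_{s\times r}(\Cpx)$.
\item Let $\Nc\supseteq\Mc$ be tracial, let $Y\in M_{s\times r}(\Sc(\Nc))$, and suppose that $YU$ is invertible.
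Then
\begin{equation}\label{eq:TY}
T_Y=T+b^{-1}f^*U(YU)^{-1}Ye\,a^{-1}
\end{equation}
belongs to every closed rational subalgebra of $\Sc(\Nc)$ that contains $\Xc$ and the entries of $Y$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $0\in\Xc$.

\smallskip\noindent{\em Step 1. Duality.}
For $\xi,\eta\in\Mc^k$, consider the normal functional $\omega_{\xi,\eta}(S)=\sum_i\langle S\xi_i,\eta_i\rangle$ on $B(\Hc)$.
We identify it with the tensor $\sum_i\xi_i\otimes\overline{\eta_i}$.
For $X\in\Sc(\Mc)$, put
$$\xi_X=\begin{pmatrix}1\\X\end{pmatrix}(1+X^*X)^{-1/2},\qquad\eta_X=\begin{pmatrix}-X^*\\1\end{pmatrix}(1+XX^*)^{-1/2}.$$
These columns lie in $\Mc^2$.
The graph of $X$ is $\xi_X\Hc$ and its orthogonal complement is $\eta_X\Hc$.
Hence $\Xc'$ is the joint kernel of the functionals $\omega_{\xi_Xx,\,\eta_Xy}$, where $X\in\Xc$ and $x,y\in\Mc$.
Since $\omega_{\xi_T,\eta_T}$ vanishes on $\Xc'$, it lies in their norm closed linear span.

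Thus there are $X_1,\ldots,X_n\in\Xc$ and columns $\zeta'\in\Mc^n$, $\xi,\eta\in\Mc^{2n}$ such that, with $D=\bigoplus_k\binom1{X_k}$,
$$\xi=D\zeta',\qquad\eta^*D=0,\qquad\|\omega_{\xi,\eta}-\omega_{\xi_T,\eta_T}\|<\delta.$$
The singular value decomposition expresses the difference as $\omega_{e_0,f_0}$, where $\|e_0\|_2^2=\|f_0\|_2^2<\delta$.
The entries of $e_0$ and $f_0$ are linear combinations of entries of $\xi,\xi_T,\eta,\eta_T$, so they lie in $\Mc$.
Put $\xi''=(\xi_T,e_0)$ and $\eta''=(\eta_T,f_0)$, and let $l$ be the length of these columns.

\smallskip\noindent{\em Step 2. A linear system.}
The columns $x=(\xi,\xi'')$ and $y=(\eta,-\eta'')$ satisfy $\omega_{x,y}=0$.
Write $x=\sum x_i\otimes h_i$ and $y=\sum y_j\otimes k_j$, where $h_i,k_j\in\Cpx^{2n+l}$ and each of the families $(x_i)$, $(y_j)$ is linearly independent in $\Mc$.
Then $\sum_{i,j}\langle h_i,k_j\rangle\,x_i\otimes\overline{y_j}=0$, so $h_i\perp k_j$ for all $i,j$.
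The orthogonal projection $Q\in M_{2n+l}(\Cpx)$ onto the span of the $k_j$ therefore satisfies $Qx=0$ and $Qy=y$.

For $\theta>0$, define a matrix $B$ with $n+l$ columns by
$$Bz=\big(z'',\ \theta^{-1}Q(Dz',z''),\ \theta z\big),\qquad z=(z',z'')\in\Sc(\Mc)^n\oplus\Sc(\Mc)^l.$$
Its entries lie in the linear span of $1$ and $\Xc$.
For $\zeta=(\zeta',\xi'')$ we have $B\zeta=(\xi'',0,\theta\zeta)$.
For every $z$ we have
$$(\eta'',\theta y,0)^*Bz=\eta''^*z''+\eta^*Dz'-\eta''^*z''=0.$$
Put $e=(e_0,0,\theta\zeta)$ and $f=(f_0,\theta y,0)$, and fix $\theta$ so small that $\|e\|_2\|f\|_2<\delta$.
Let $B_1$ and $B_2$ be the first two rows of $B$, and let $B_3$ consist of the remaining $r$ rows.
The identities above say that
\begin{equation}\label{eq:system}
B_1\zeta=a,\quad B_2\zeta=Ta,\quad B_3\zeta=e,\quad b(B_2-TB_1)+f^*B_3=0.
\end{equation}

\smallskip\noindent{\em Step 3. Elimination.}
Put $s=n+l-1$, so that $r>s$.
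The row $B_1$ selects one coordinate of $z$.
Let $\Xi_0$ be the inclusion of the other $s$ coordinates.
Because of the last block of $B$, there is a scalar matrix $Y_0$ with $Y_0B_3\Xi_0=1$.
So in the polar decomposition $B_3\Xi_0=Uh$, the matrix $U$ is an isometry and $h$ is invertible.
Moreover $Y_0U=h^{-1}$, which proves~(a).

Put $\Xi=\Xi_0h^{-1}$.
Then $B_1\Xi=0$ and $B_3\Xi=U$, and~\eqref{eq:system} gives $B_2\Xi=-b^{-1}f^*U$.
Let $Y$ be as in~(b) and consider the square matrix $W=\binom{B_1}{YB_3}$.
We have
$$W\begin{pmatrix}\zeta&\Xi\end{pmatrix}=\begin{pmatrix}a&0\\Ye&YU\end{pmatrix}.$$
Hence $W$ is invertible, and the first column of $W^{-1}$ is $(\zeta-\Xi(YU)^{-1}Ye)a^{-1}$.
Applying $B_2$ to this column gives $T_Y$.
Now~(b) follows from Lemma~\ref{lem:matrix}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bicomm}]
Let $S\in\Xc'$ and let $\widetilde S$ be its extension to $L^2(\Mc_1)$ from Lemma~\ref{lem:change}(b).
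By Lemma~\ref{lem:permute}(a), $\widetilde S$ permutes with all of $\Rc(\Xc)$.
Hence $S$ permutes with all of $\Sc(\Mc)\cap\Rc(\Xc)$.

Conversely, let $T\in\Xc''$ and $\delta>0$, and apply Proposition~\ref{prop:system}.
The algebra $\Rc(\Xc)$ contains the group algebra of $\Fb_2$, and therefore contains $L(\Fb_2)$.
Since $L(\Fb_2)$ contains a copy of $L(\Fb_\infty)$, there is an $s\times r$ matrix $Y$ over $\Rc(\Xc)$ that is circular over $\Mc$.
Then $T_Y\in\Rc(\Xc)$, and Lemma~\ref{lem:cauchy} gives
$$\|b(T_Y-T)a\|_{1/3}\le C\delta.$$
The invertible operators $a$ and $b$ do not depend on $\delta$.
So $T_Y\to T$ in measure as $\delta\to0$, and $T\in\Rc(\Xc)$.

If $\Xc\subseteq\Lc_{\log}(\Mc)$, then $\Rc(\Xc)$ is the closure of $\Pc(\Xc)$, by Proposition~\ref{prop:inverse}.
\end{proof}

\section{Hyperinvariant subspaces}\label{sec:hyp}

\begin{lem}\label{lem:idem}
If $p\Hc$ is hyperinvariant for $\Xc\subseteq\Sc(\Mc)$, then $p$ is the kernel projection of an idempotent $E\in\Rc(\Xc)\cap\Lc_{\log}(\Mc_1)$.
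\end{lem}
\begin{proof}
We may assume that $p\ne0,1$.
Choose $*$-free Haar unitaries $u_0,u_1,u_2\in L(\Fb_2)$ and a projection $q\in W^*(u_0)$ with $\tau(q)=1-\tau(p)$.
By Voiculescu's computation for two free projections~\cite[Example~3.6.7]{VDN}, $p$ and $q$ are complementary, and near $0$ the distribution of $p+q$ has a density that is $O(t^{-1/2})$.
So the idempotent $E=q(p+q)^{-1}$ lies in $\Lc_{\log}(\Nc)$, where $\Nc=\Mc*W^*(u_0)$, and its kernel projection is $p$.

Suppose that $S\in B(L^2(\Nc))$ permutes with $\Xc\cup\{q\}$.
Then $S$ preserves $p$ by Lemma~\ref{lem:change}(a), so it permutes with $E$ by Lemma~\ref{lem:permute}(b).
Apply Theorem~\ref{thm:bicomm} to $\Xc\cup\{q\}\subseteq\Sc(\Nc)$, with $u_1,u_2$ in the roles of $u,v$.
It shows that $E$ lies in the closed rational subalgebra generated by $\Xc\cup\{q,u_1,u_2\}$, which is contained in $\Rc(\Xc)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
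For any sequence $A_n\in\Rc(\Xc)$, the set described in~(b) is the closed subspace
\begin{equation}\label{eq:K}
\Kc=\{\xi\in\Hc\mid\|(1-\Gamma(A_n))(\xi,0)\|\to0\}.
\end{equation}
If $S\in\Xc'$ and $(\xi_n)$ is a sequence as in~(b) for $\xi$, then $(\widetilde S\xi_n)$ is one for $S\xi$.
So $\Kc$ is hyperinvariant, and (b) implies~(a).

Assume~(a) and let $E$ be as in Lemma~\ref{lem:idem}.
If $A_n\to E$ in measure, then $\Gamma(A_n)\to\Gamma(E)$ strongly, so $\Kc=\Hc\cap\ker E=p\Hc$.
In general we can take $A_n=E$.
When $\Xc\subseteq\Lc_{\log}(\Mc)$, we can take $A_n\in\Pc(\Xc)$, by Proposition~\ref{prop:inverse}.
This proves~(b).

Assume~(c), and let $S\in\Xc'$.
Let $\Qc$ be the von Neumann algebra generated by $u,v,x,y$, and extend $S$ to $\widetilde S$ on $L^2(\Mc*\Qc)$.
By Lemma~\ref{lem:permute}(a), $\widetilde S$ permutes with $A_n+\frac1nZ$, with its resolvents, and with $E(A_n+\frac1nZ)$.
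Hence $\widetilde S$ preserves each $P(A_n+\frac1nZ,\Db)$, and therefore preserves $p$.
This proves~(a).

It remains to show that (a) implies~(c).
We first note that, for fixed $\eps>0$, the map $A\mapsto P(A+\eps Z,\Db)$ on $\Lc_{\log}(\Mc_1)$ is continuous from the measure topology to the strong topology.
Indeed, let $\Sigma_k(A)$ be the Riemann sum for $E(A+\eps Z)$ based on the $2^k$-th roots of unity.
It depends continuously on $A$.
The Lipschitz bound in Theorem~\ref{thm:known}(b) gives
$$\|\Sigma_{k+1}(A)-\Sigma_k(A)\|_t^t\le C_{\eps,t}\,2^{k(1-2t)}.$$
So $\Sigma_k(A)$ converges uniformly in $A$.
Thus $E(A+\eps Z)$ and its range projection depend continuously on $A$.

Now assume~(a), with $p\ne0,1$, and let $E$ be as in Lemma~\ref{lem:idem}.
We have $\nu_{2E}=\tau(p)\delta_0+(1-\tau(p))\delta_2$.
Fix a free ultrafilter and let $P$ be the projection in the ultrapower represented by $P(2E+\frac1nZ,\Db)$.
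By Theorem~\ref{thm:known}(c), $\tau(P)=\tau(p)$, and $EP=PEP$ is an idempotent with Brown measure $\delta_0$.
Hence $EP=0$, so $P\le p$, and so $P=p$.
Since the ultrafilter was arbitrary, $P(2E+\frac1nZ,\Db)\to p$ strongly.
By continuity, we obtain~(c) on choosing $A_n\in\Pc(\Xc)$ close enough to $2E$.

If $p=1$, take $A_n=0$, and if $p=0$, take $A_n=2$.
In these cases the traces $\nu_{A_n+Z/n}(\Db)$ tend to $1$ and $0$, respectively.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:crit}]
If $p\Hc$ is a nontrivial hyperinvariant subspace, choose $A_n\in\Pc(\Xc)$ converging to the idempotent $E$ of Lemma~\ref{lem:idem}.
We have $Ep=0$ and $E\ne0$.

Conversely, let $p$ and $A_n$ be given, and let $\Kc$ be the hyperinvariant subspace~\eqref{eq:K}.
There are projections $q_n\in\Mc_1$ with $\tau(q_n)\to1$ and $\|A_npq_n\|\to0$.
Using $\xi_n=pq_n$, we see that the vector $p$ lies in $\Kc$.
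The vector $1$ does not, because
$$\|(1-\Gamma(A_n))(1,0)\|^2=\tau\big(|A_n|^2(1+|A_n|^2)^{-1}\big)$$
does not tend to $0$.
\end{proof}

\section{The density theorem}\label{sec:density}

In this section, $\Mc$ is a II$_1$-factor and $\Bc\subseteq\Sc(\Mc)$ is a closed rational subalgebra.

\begin{defi}
We call $\Bc$ {\em averaging} if there is a net of finite families $(a_i)$ in $\Bc\cap\Mc$ along which
\begin{equation}\label{eq:avg}
\sum_i\tau(a_ixa_i^*y)\to\tau(x)\tau(y),\qquad(x,y\in\Mc).
\end{equation}
\end{defi}

\begin{lem}\label{lem:avg}
Each of the hypotheses {\rm (a)}, {\rm (b)} and {\rm (c)} of Theorem~\ref{thm:density} implies that $\Bc$ is averaging.
\end{lem}
\begin{proof}
Let $\Nc\subseteq\Mc$ be a von Neumann subalgebra.
Recall that the conditional expectation onto $\Nc'\cap\Mc$ is a pointwise $\|\cdot\|_2$-limit of convex combinations of conjugations by unitaries of $\Nc$.
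This settles case~(b).

In case~(c), the map $\Phi(x)=\sum a_ixa_i^*$ is a contraction for both $\|\cdot\|$ and $\|\cdot\|_2$, and
$$\sum_i\|a_ix-xa_i\|_2^2=2\|x\|_2^2-2\operatorname{Re}\tau(x^*\Phi(x)).$$
So a self-adjoint fixed point of $\Phi$ commutes with every $a_i$, and must be a scalar.
By the mean ergodic theorem, $\frac1n\sum_{k<n}\Phi^k(x)\to\tau(x)1$ in $\|\cdot\|_2$.
This gives~\eqref{eq:avg}.

In case~(a), let $\Ac\subseteq\Bc$ be the masa and let $E_\Ac$ be the conditional expectation onto it.
Let $\mathcal C$ be the pointwise closure of the convex cone of bilinear forms on the left of~\eqref{eq:avg}.
By the first paragraph, $\mathcal C$ contains the form
$$\beta_a(x,y)=\tau(aE_\Ac(x)a^*E_\Ac(y))$$
for every $a\in\Bc\cap\Mc$.
Let $(p_i)$ be a finite partition of unity by projections in $\Ac$.
For each $i,j$, choose a maximal set $F_{ij}$ of nonzero elements of $p_j(\Bc\cap\Mc)p_i$ such that
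$$\sum_{a\in F_{ij}}E_\Ac(aa^*)\le\tau(p_i)p_j,\qquad\sum_{a\in F_{ij}}E_\Ac(a^*a)\le\tau(p_j)p_i.$$
The two deficits have the same trace.
If they were nonzero, they would dominate positive multiples of nonzero projections $q\le p_j$ and $q'\le p_i$ in $\Ac$.
By transitivity, $q(\Bc\cap\Mc)q'\ne0$, and a small nonzero element of this space could be added to $F_{ij}$.
So both inequalities are equalities.

Let $\beta\in\mathcal C$ be the sum of the $\beta_a$ over all $a\in\bigcup F_{ij}$.
Then $\beta(p_i,p_j)=\tau(p_i)\tau(p_j)$.
By the Cauchy--Schwarz inequality, $|\beta(x,y)|\le\|E_\Ac(x)\|_2\|E_\Ac(y)\|_2$.
Hence $\beta(x,y)\to\tau(x)\tau(y)$ as the partition is refined.
\end{proof}

The next proof combines the Gaussian calculation behind Voiculescu's asymptotic freeness~\cite{VDN} with a step-by-step choice in the spirit of Popa~\cite{Po95}.

\begin{lem}\label{lem:clt}
Suppose that $\Bc$ is averaging.
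Let $F\subseteq\Mc$ be finite and let $l\ge1$.
There are uniformly bounded $l$-tuples $x^{(k)}$ in $\Mc$ and $l$-tuples $y^{(k)}$ in $\Bc$ such that $x^{(k)}-y^{(k)}\to0$ in measure, and the joint $*$-moments of $x^{(k)}$ and $F$ converge to those of $c$ and $F$, where $c$ is an $l$-tuple that is circular over $\Mc$.
\end{lem}
\begin{proof}
By a {\em Gaussian element} we mean a finite sum $X=\sum g_ia_i$, where the $g_i$ are independent standard complex Gaussian variables and the $a_i\in\Mc$ satisfy $\sum a_ia_i^*\le1$ and $\sum a_i^*a_i\le1$.
By the noncommutative Khintchine inequality~\cite{LP}, $\Eb\,\tau(|X|^t)\le C_t$ for $2\le t<\infty$, with $C_t$ independent of $X$.

\smallskip\noindent{\em Step 1. For every finite $G\subseteq\Mc$ and $\eps>0$, there is a Gaussian element $X$ with $\Eb\dist_2(X,\Bc\cap\Mc)<\eps$ and}
\begin{equation}\label{eq:step1}
|\Eb\,\tau(XxX^*y)-\tau(x)\tau(y)|<\eps,\qquad\Eb\,|\tau(Xx)|^2<\eps,\qquad(x,y\in G).
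\end{equation}
Along the net in~\eqref{eq:avg}, the operators $R=\sum a_ia_i^*$ and $R'=\sum a_i^*a_i$ tend to $1$ weakly in $L^1$.
Passing to convex combinations, we may assume that they do so in norm.
Put
$$a_i'=\max(R,1)^{-1/2}\,a_i\,\max(R',1)^{-1/2}.$$
Then $X=\sum g_ia_i'$ is a Gaussian element, and
$$\Big(\sum_i\|a_i-a_i'\|_2^2\Big)^{1/2}\le\|R-1\|_1^{1/2}+\|R'-1\|_1^{1/2}\to0.$$
This gives the distance estimate, and shows that~\eqref{eq:avg} also holds for $(a_i')$.
If $p_1,\ldots,p_n$ are orthogonal projections of trace $1/n$, then
$$\sum_i|\tau(a_i'x)|^2\le\sum_{i,j}\|p_ja_i'xp_j\|_2^2\to\sum_j\tau(xp_jx^*)\tau(p_j)=\frac{\|x\|_2^2}n.$$
Since $n$ is arbitrary, Step~1 follows.

\smallskip\noindent{\em Step 2. A central limit argument.}
Fix $d$ and $N$.
We choose independent Gaussian elements $X_1,\ldots,X_{lN}$ one after another, by Step~1.
When choosing $X_j$, we let $G$ consist of all words of length at most $d$ in the elements of $F$, the coefficients of $X_1,\ldots,X_{j-1}$, and their adjoints.
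We take $\eps$ as small as is required below.
Put
$$x_h=N^{-1/2}\sum_{(h-1)N<j\le hN}X_j,\qquad(1\le h\le l).$$

Consider the expectation of a product of traces of words in the $x_h$, the elements of $F$ and their adjoints, of total length at most $d$.
Expand it in the $X_j$.
A term vanishes unless each $X_j$ occurs as often as $X_j^*$.
By H\"older's inequality and counting, the terms in which some index occurs more than twice contribute $O(1/N)$ in total.
Each remaining term determines a pairing of the letters.

In such a term, integrate out the $X_j$ in decreasing order of $j$.
At each stage, the other letters are linear in finitely many earlier Gaussian variables, and the products of their coefficients lie in $G$.
By~\eqref{eq:step1}, if $\eps$ was chosen small enough, the integration has the following effect, up to an error of at most $1/N$:
$$\tau(X_jxX_j^*y)\mapsto\tau(x)\tau(y),\qquad\tau(X_jx)\,\tau(X_j^*y)\mapsto0.$$
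Under these rules, a pairing that joins two traces gives zero.
A crossing pairing also gives zero, since integrating one of two crossing pairs puts the letters of the other in different traces.
A noncrossing pairing gives the product of the traces of the elements of $F\cup F^*$ over its complementary regions.
This is the free Wick formula for a tuple that is circular over $\Mc$.

Applying this to one trace and to a product of two traces, we see that each joint $*$-moment of length at most $d/2$ converges in mean square to the desired value as $N\to\infty$.
We may also arrange that $\Eb\dist_2(x_h,\Bc\cap\Mc)\to0$.
Letting $d\to\infty$ and choosing suitable realizations, we obtain tuples with the required moments and distances.
The limiting law of $|x_h|$ is supported in $[0,2]$.
So replacing $x_h$ by $x_h1_{[0,3]}(|x_h|)$ changes it by $o(1)$ in every $L^t$, $t<\infty$, and makes the tuples uniformly bounded.
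\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
By Proposition~\ref{prop:inverse} and Lemma~\ref{lem:avg}, $\Bc$ is an averaging closed rational subalgebra.
Let $T\in\Bc''$ and $\delta>0$, and apply Proposition~\ref{prop:system} with $\Xc=\Bc$.
Let $Y$ be an $s\times r$ matrix that is circular over $\Mc$.
Apply Lemma~\ref{lem:clt}, with $F$ the set of entries of $U$, $e$ and $f$, to obtain matrices $Y_k\in M_{s\times r}(\Bc)$ that approximate $Y$.
After adding $t_kY_0$ for suitable scalars $t_k\to0$, we may assume that every $Y_kU$ is invertible.
Then $T_{Y_k}\in\Bc$, and
$$w_k:=b(T_{Y_k}-T)a=f^*U(Y_kU)^{-1}Y_ke.$$

We claim that the distribution of $|w_k|$ converges weakly to that of $|w|$, where $w=f^*U(YU)^{-1}Ye$.
For $\theta>0$, replace $(Y_kU)^{-1}$ by $\max(|Y_kU|^2,\theta)^{-1}(Y_kU)^*$, and do the same for $Y$.
For the modified operators, the convergence follows by polynomial approximation.
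The modification has rank at most $s\,\tau_s(1_{[0,\theta]}(|Y_kU|^2))$.
The upper limit of this as $k\to\infty$ tends to $0$ with $\theta$, because $YU$ is injective.
This proves the claim.

By Lemma~\ref{lem:cauchy}, $\|w\|_{1/3}\le C\delta$.
So, for large $k$,
$$\tau\big(1_{[\sqrt\delta,\infty)}(|w_k|)\big)\le C^{1/3}\delta^{1/6}+\delta.$$
Letting $\delta\to0$, we conclude that $T\in\Bc$.
\end{proof}

\begin{cor}\label{cor:one}
Let $\Mc$ be any tracial von Neumann algebra and let $\Xc\subseteq\Mc$.
Then every element of $\Xc''$ is a limit in measure of polynomials in $u$ and the elements of $\Xc$.
\end{cor}
\begin{proof}
If $\Xc$ consists of scalars, then so does $\Xc''$.
Otherwise, fix a nonscalar $X\in\Xc$.
Put $\Nc=\Mc*W^*(u)$, and let $\Bc\subseteq\Sc(\Nc)$ be the closure of the polynomials in question.
By Proposition~\ref{prop:inverse}, $\Bc$ contains $W^*(u)$, which is a masa in $\Nc$ by~\cite{Po83}.
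A projection $p\in\Nc$ that is invariant under $\Bc\cap\Nc$ therefore lies in $W^*(u)$.
By freeness,
$$0=\|(1-p)Xp\|_2^2=\tau(p)\tau(1-p)\|X-\tau(X)\|_2^2,$$
so $p\in\{0,1\}$.
In particular, $\Nc$ is a II$_1$-factor.
Theorem~\ref{thm:density}(a) and Lemma~\ref{lem:change}(a) now give $\Xc''\subseteq\Bc''=\Bc$.
\end{proof}

\section{Reflexive lattices}\label{sec:lattice}

\begin{lem}\label{lem:complement}
Let $\Nc$ be an irreducible subfactor of a II$_1$-factor $\Mc$.
Then every projection $p\in\Mc$ has a complement in $\Nc$.
\end{lem}
\begin{proof}
Fix a projection $e\in\Nc$ with $\tau(e)=1-\tau(p)$.
The function $\rho(x)=\rk((1-p)xe)$ is lower semicontinuous on $\Sc(\Nc)$.
If $c$ is circular over $\Mc$, then $(1-p)ce$ has rank $\tau(e)$.
Indeed, by Lemma~\ref{lem:circ} it has the same rank as $ece$, which is circular in the corner.
So Lemma~\ref{lem:clt}, applied to $\Bc=\Sc(\Nc)$, gives $\sup\rho=\tau(e)$.

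For $A,A_0\in\Sc(\Mc)$, we have $\rk(A+tA_0)\ge\rk(A_0)$ for all but countably many $t\in\Cpx$.
To see this, multiply on the left by the generalized inverse of $A_0$ and compress to the support of $|A_0|$.
It follows that each open set $\{\rho>\tau(e)-\frac1n\}$ is dense.
By Baire's theorem, $\rho(x)=\tau(e)$ for some $x\in\Sc(\Nc)$.
The range projection of $xe$ is a complement of $p$.
\end{proof}

The ring operations in the next proof are the classical ones of von Staudt and von Neumann~\cite{vN}.

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
(a) Let $\Lambda$ be the lattice and let $\Nc\subseteq\Mc$ be the subfactor.
The letters $e,f,g$, with or without decorations, denote projections in $\Nc$.
If $e\perp f$ and $x\in f\Sc(\Mc)e$, let $G_e(x)$ be the range projection of $e+x$.
It depends continuously on $x$, and it lies in $\Lambda$ when $x\in\Nc$.

We use three identities.
They are checked directly in the lattice of principal right ideals of $\Sc(\Mc)$, where join and meet are sum and intersection.
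If $e,f,g$ are mutually orthogonal and $y\in g\Sc(\Mc)f$, then
\begin{equation}\label{eq:compose}
G_e(-yx)=(G_e(x)\vee G_f(y))\wedge(e+g).
\end{equation}
If $e=\sum e_i$ and $f=\sum f_j$ are finite orthogonal sums, then
\begin{align}
G_{e_i}(f_jxe_i)&=\big((G_e(x)\wedge(e_i+f))\vee(f-f_j)\big)\wedge(e_i+f_j),\label{eq:cut}\\
G_e(x)&=\bigvee_i\bigwedge_j\big(G_{e_i}(f_jxe_i)\vee(f-f_j)\big).\label{eq:glue}
\end{align}

Call $(e,f)$ a {\em small pair} if $e\perp f$ and $\tau(e),\tau(f)\le\frac16$.
Let $\Bc$ be the set of all $x\in\Sc(\Mc)$ such that $G_e(\alpha x\beta)\in\Lambda$ for all small pairs $(e,f)$, all $\alpha\in f\Nc$ and all $\beta\in\Nc e$.
This set is closed in measure, contains $\Nc$, and is stable under multiplication by $\Nc$ on either side.
We claim that
\begin{equation}\label{eq:move}
\text{if $(e,f)$ is small, $x\in f\Sc(\Mc)e$ and $G_e(x)\in\Lambda$, then $x\in\Bc$.}
\end{equation}
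Given another small pair $(e',f')$, choose a small pair $(e'',f'')$ that is orthogonal to $e\vee f\vee e'\vee f'$, with $e''\sim e$ and $f''\sim f$ in $\Nc$.
By composing with elements of $\Nc$ as in~\eqref{eq:compose}, we can pass from $(e,f)$ to $(e'',f)$, then to $(e'',f'')$, then to $(e',f'')$, and finally to $(e',f')$.
This proves~\eqref{eq:move}.

We check that $\Bc$ is a closed rational subalgebra.
Let $x_1,x_2\in\Bc$, and let $e,f,\alpha,\beta$ be as in the definition of $\Bc$.
Choose partial isometries $v_k\in\Nc$ from $f$ onto $f_k$, where $e,f,f_1,f_2$ are mutually orthogonal.
By~\eqref{eq:glue}, $G_e(v_1\alpha x_1\beta+v_2\alpha x_2\beta)\in\Lambda$.
Composing with $-(v_1^*+v_2^*)$ shows that $x_1+x_2\in\Bc$.

Next, let $(e_{ij})$ be $6\times6$ matrix units in $\Nc$.
Choose a partial isometry $w\in\Nc$ from $e_{kk}$ onto a projection orthogonal to $e+f$.
Applying~\eqref{eq:compose} to $wx_2\beta$ and $-\alpha x_1w^*$ gives $x_1e_{kk}x_2\in\Bc$.
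Summing over $k$ gives $x_1x_2\in\Bc$.

Finally, if $x\in e_{11}\Bc e_{11}$ is invertible in the corner, then $G_{e_{11}}(e_{21}x)=G_{e_{22}}(x^{-1}e_{12})$.
So $x^{-1}\in\Bc$ by~\eqref{eq:move}.
By Lemma~\ref{lem:matrix}, $\Bc\cong M_6(e_{11}\Bc e_{11})$ is a closed rational subalgebra.
Theorem~\ref{thm:density}(b) now gives $\Bc=\Bc''$.

Let $p\in\Mc$ be a projection and let $q\in\Nc$ be a complement, as in Lemma~\ref{lem:complement}.
The idempotent $E$ with range $p$ and kernel $q$ has the form $1-q+x$, where $x\in q\Sc(\Mc)(1-q)$, and $p=G_{1-q}(x)$.
By~\eqref{eq:cut}, \eqref{eq:glue} and~\eqref{eq:move}, we have $p\in\Lambda$ if and only if $E\in\Bc$.
In particular, every element of $\Lambda$ is the range projection of an element of $\Bc$, so $\Bc'\subseteq\Alg\Lambda$.
If $p\in\Lat\Alg\Lambda$, then every $S\in\Bc'$ preserves $p$ and $q$, and so permutes with $E$.
Hence $E\in\Bc''=\Bc$, and $p\in\Lambda$.

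(b) The subfactor $L(\Fb_2)\subseteq\Mc_1$ is irreducible~\cite{Po83}, so $\Lambda_1$ is reflexive by~(a).
With Lemma~\ref{lem:change}(a), this gives $\Lat\Alg\Lambda\subseteq\Mc\cap\Lambda_1$.
Conversely, let $S\in\Alg\Lambda$.
The projections preserved by $\widetilde S$ form a strongly closed lattice, which therefore contains $\Lambda_1$.
So $S$ preserves every element of $\Mc\cap\Lambda_1$.
\end{proof}

\appendix

\section{Hyperinvariant subspaces that are not invariant}\label{app:hyp}

Question~A.6 of~\cite{DSZ} asks whether a hyperinvariant subspace $\Kc$ of a closed operator $T$ must be invariant, or at least quasi-invariant, in particular when $W^*(T)$ is finite.
Quasi-invariance means that $\{\xi\in\Kc\cap\operatorname{dom}(T)\mid T\xi\in\Kc\}$ is dense in $\Kc$.
The answer is negative.

\begin{prop}
Let $\Mc$ be the hyperfinite II$_1$-factor.
There is $T\in\bigcap_{t<2}L^t(\Mc)$ with $\{T\}'=\Mc'$.
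Thus $p\Hc$ is $T$-hyperinvariant for every projection $p\in\Mc$.
Some of these subspaces are not quasi-invariant under $T$.
\end{prop}
\begin{proof}
Write $\Mc=L^\infty(\mathbb Z_2)\rtimes\mathbb Z$, where $\mathbb Z$ acts on the $2$-adic integers by translation.
Let $e_{n,j}$ be the indicator function of $j+2^n\mathbb Z_2$, and let $V$ be the canonical unitary, so that $Ve_{n,j}V^*=e_{n,j+1}$.
Put
$$\lambda_n=(n+1)2^{n/2},\qquad g=\sum_{n\ge0}\lambda_n(e_{n,0}-e_{n+1,0}),\qquad T=gVg^{-1}.$$
Then $g\ge1$, and $g,T\in L^t(\Mc)$ for all $t<2$.

Let $S\in\{T\}'$.
Fix $k$ and $i\not\equiv i'\pmod{2^k}$.
Let $\xi\in e_{k,i}\Hc$ and $\eta\in e_{k,i'}\Hc\cap\operatorname{dom}(g)$.
For $n\ge k$, write $\eta=\sum_j\eta_j$, where $\eta_j=e_{n,j}\eta$, $0\le j<2^n$ and $j\equiv i'\pmod{2^k}$.
Since $V^{-j}g^{-1}\xi$ is orthogonal to $e_{k,0}\Hc$, we have $\xi\in\operatorname{dom}(T^{-j})$ and $\|T^{-j}\xi\|\le\lambda_k\|\xi\|$.
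Also $V^{-j}g\eta_j\in e_{n,0}\Hc$.
Since $S$ permutes with $T^{-j}$, it follows that
$$|\langle S\xi,\eta_j\rangle|=|\langle ST^{-j}\xi,\,g^{-1}V^{-j}g\eta_j\rangle|\le\lambda_k\lambda_n^{-1}\|S\|\,\|\xi\|\,\|g\eta_j\|.$$
Summing over $j$ gives
$$|\langle S\xi,\eta\rangle|\le\lambda_k\lambda_n^{-1}2^{n/2}\|S\|\,\|\xi\|\,\|g\eta\|,$$
which tends to $0$ as $n\to\infty$.
So $S$ commutes with every $e_{k,i}$.
By Lemma~\ref{lem:permute}(a), it permutes with $g$, and hence with $V=g^{-1}Tg$ and with $V^{-1}$.
Thus $S\in\Mc'$.

Finally, $T$ is injective and $e_{1,0}Te_{1,0}=0$.
So $T$ maps no nonzero vector of $e_{1,0}\Hc$ into $e_{1,0}\Hc$.
\end{proof}

By Theorem~\ref{thm:bicomm}, every operator affiliated to the hyperfinite II$_1$-factor is a limit in measure of polynomials in $u$, $v$ and this operator $T$.

\section{A transitive algebra that is not dense in measure}\label{app:fock}

The commutant in Theorem~\ref{thm:density} must be taken in $B(\Hc)$, and not in $\Mc$ or $\Sc(\Mc)$.
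The example below uses the Fock space operators that underlie Voiculescu's dual systems~\cite{Vo98}.

\begin{prop}
Let $c$ be a circular element, let $\Mc=W^*(c)*L(\Fb_2)$, and let $\Ac$ be the unital algebra generated by $c$ and the generators $u,v$ of $L(\Fb_2)$.
Then $\Ac$ generates $\Mc$ and has no nontrivial invariant projection in $\Mc$, and only scalars in $\Sc(\Mc)$ commute with $\Ac$.
However, $c^*$ is not in the closure of $\Ac$ in measure.
\end{prop}
\begin{proof}
In a finite von Neumann algebra, a projection that is invariant under a unitary commutes with it.
An affiliated operator that commutes with $u$ and $v$ is affiliated to $L(\Fb_2)'\cap\Mc$.
So the first assertions follow from the irreducibility of $L(\Fb_2)$.

Identify $L^2(W^*(c))$ with the full Fock space over $\Cpx^2$.
Then $c=\ell_1+\ell_2^*$, where $\ell_1,\ell_2$ are the left creation operators.
The right creation operator $r_1$ commutes with $c$, whereas $c^*r_1-r_1c^*$ is the projection onto the vacuum vector.
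So $c^*\notin\{c\}''$, and Theorem~\ref{thm:bicomm} applies.
\end{proof}

We have not been able to decide whether hypotheses (a)--(c) of Theorem~\ref{thm:density} can be replaced, up to similarity, by transitivity in the ultrapower.

\begin{ques}
Let $\Ac$ be a unital subalgebra of a II$_1$-factor $\Mc$ that has no nontrivial invariant projection in an ultrapower of $\Mc$.
Is there an invertible $g\in\Sc(\Mc)$ such that $g\Ac g^{-1}$ is dense in measure in its bicommutant?
\end{ques}

\begin{thebibliography}{99}

\bibitem{Ar67} W. Arveson, \emph{A density theorem for operator algebras}, Duke Math. J. \textbf{34} (1967), 635--647.

\bibitem{Ar74} W. Arveson, \emph{Operator algebras and invariant subspaces}, Ann. of Math. (2) \textbf{100} (1974), 433--532.

\bibitem{BS} D. P. Blecher and B. Solel, \emph{A double commutant theorem for operator algebras}, J. Operator Theory \textbf{51} (2004), 435--453.

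\bibitem{Ch} T.-K. Chan, \emph{A negative answer to the relative invariant subspace problem for type II and III factors}, preprint (2026), arXiv:2612.20029.

\bibitem{Dy} K. Dykema, \emph{Hyperinvariant subspaces for some $B$-circular operators}, Math. Ann. \textbf{333} (2005), 485--523.

\bibitem{DH} K. Dykema and U. Haagerup, \emph{Invariant subspaces of the quasinilpotent DT-operator}, J. Funct. Anal. \textbf{209} (2004), 332--366.

\bibitem{DSZ} K. Dykema, F. Sukochev and D. Zanin, \emph{An upper triangular decomposition theorem for some unbounded operators affiliated to II$_1$-factors}, arXiv:1509.03358. Numbering refers to the version of September 2015.

\bibitem{FK} T. Fack and H. Kosaki, \emph{Generalized $s$-numbers of $\tau$-measurable operators}, Pacific J. Math. \textbf{123} (1986), 269--300.

\bibitem{FHR} J. Fang, D. Hadwin and M. Ravichandran, \emph{On transitive algebras containing a standard finite von Neumann subalgebra}, J. Funct. Anal. \textbf{252} (2007), 581--602.

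\bibitem{GY} L. Ge and W. Yuan, \emph{Kadison--Singer algebras, II: General case}, Proc. Natl. Acad. Sci. USA \textbf{107} (2010), 4840--4844.

\bibitem{HS1} U. Haagerup and H. Schultz, \emph{Brown measures of unbounded operators affiliated with a finite von Neumann algebra}, Math. Scand. \textbf{100} (2007), 209--263.

\bibitem{HS2} U. Haagerup and H. Schultz, \emph{Invariant subspaces for operators in a general II$_1$-factor}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{109} (2009), 19--111.

\bibitem{HY} C. Hou and W. Yuan, \emph{Minimal generating reflexive lattices of projections in finite von Neumann algebras}, Math. Ann. \textbf{353} (2012), 499--517.

\bibitem{Is} J. R. Isbell, \emph{Epimorphisms and dominions}, Proc. Conf. Categorical Algebra (La Jolla, 1965), Springer, 1966, 232--246.

\bibitem{Liu} Z. Liu, \emph{A double commutant theorem for Murray--von Neumann algebras}, Proc. Natl. Acad. Sci. USA \textbf{109} (2012), 7676--7681.

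\bibitem{LP} F. Lust-Piquard and G. Pisier, \emph{Noncommutative Khintchine and Paley inequalities}, Ark. Mat. \textbf{29} (1991), 241--260.

\bibitem{vN} J. von Neumann, \emph{Continuous geometry}, Princeton University Press, 1960.

\bibitem{NSS} A. Nica, D. Shlyakhtenko and R. Speicher, \emph{Operator-valued distributions. I. Characterizations of freeness}, Int. Math. Res. Not. (2002), 1509--1538.

\bibitem{OA} OpenAI, \emph{Invariant-projection counterexamples for every irrational rotation}, preprint (2026), github.com/openai/math.

\bibitem{Po83} S. Popa, \emph{Orthogonal pairs of $*$-subalgebras in finite von Neumann algebras}, J. Operator Theory \textbf{9} (1983), 253--268.

\bibitem{Po95} S. Popa, \emph{Free-independent sequences in type II$_1$ factors and related problems}, Ast\'erisque \textbf{232} (1995), 187--202.

\bibitem{Vo98} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory. V}, Invent. Math. \textbf{132} (1998), 189--227.

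\bibitem{VDN} D. Voiculescu, K. Dykema and A. Nica, \emph{Free random variables}, CRM Monograph Series, vol.~1, Amer. Math. Soc., 1992.

\end{thebibliography}

\end{document}
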